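\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\sM}{\mathsf M}
\newcommand{\sn}{\mathsf n}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Super-hyperbolic orbits for arbitrary masses]{Super-hyperbolic orbits and noncollision singularities for arbitrary masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
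\begin{abstract}
We prove that the planar Newtonian $N$-body problem has both super-hyperbolic orbits and noncollision singularities for every $N\ge4$ and every choice of positive masses. The size of the system can grow like $t^p$ for any $p>1$, grow faster than any given function, or blow up like $(t_*-t)^{-p}$ for any $p>0$. The proof uses no numerical computation.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study how fast the size $\cD(t)=\max_{i,k}|Q_i(t)-Q_k(t)|$ can grow in the planar $N$-body problem
\begin{equation}\label{EqN}
\ddot Q_i=\sum_{k\ne i}m_k\frac{Q_k-Q_i}{|Q_k-Q_i|^3},\qquad Q_i\in\C,\quad m_i>0.
\end{equation}
A solution on $[0,\infty)$ is \emph{super-hyperbolic} if $\cD(t)/t\to\infty$. A solution on $[0,t_*)$, $t_*<\infty$, has a \emph{noncollision singularity} if $\cD(t)\to\infty$ as $t\to t_*$. Neither is possible for $N\le3$. For $N\ge4$, the existence of the first kind was conjectured by Marchal and Saari \cite{MS}, and that of the second by Painlev\'e.

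Huang and Xue \cite{HX} constructed both kinds in a four-body problem with $m_3=m_4=1$, $m_1$ near $1$, and $m_2$ slightly larger than $m_1(m_1+2)/(2-m_1)$. Their proof includes a numerical verification of transversality conditions. We show that no condition on the masses is needed, that $N\ge 4$ may be arbitrary, and that every superlinear power of $t$ occurs as a growth rate.

\subsection{The configuration}
Label the bodies so that
\begin{equation}\label{EqLabel}
\max(m_3,m_4)\le\min(m_1,m_2).
\end{equation}
The bodies $Q_1$ and $Q_2$ recede from each other near the real axis, and the binary $Q_3$-$Q_4$ shuttles between them. The binary is very eccentric, and its major axis is almost parallel to its direction of flight. The other bodies, if any, leave near the imaginary axis.

When the binary meets $Q_1$ or $Q_2$, the triple falls towards Euler's collinear triple collision. It misses the collision because of a small angular momentum, and then follows a very eccentric Euler homographic orbit for many revolutions. Meanwhile the triangle of the three bodies oscillates slightly about its collinear shape. This causes a slow precession, which we let accumulate to one full turn and use to aim the binary at its next target. Finally the binary is ejected, with a speed that we can choose. Large speeds give a singularity. Speeds that barely suffice to overtake the target give a super-hyperbolic orbit.

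\subsection{The statements of the results}
We write $a\asymp b$ if $a/b$ stays between two positive constants.

\begin{Thm}\label{ThmMain}
Let $N\ge4$ and let $m_1,\dots,m_N>0$ be arbitrary. Then \eqref{EqN} has solutions, free of any collision, of each of the following kinds:
\begin{enumerate}
\item for every $p>1$, a solution on $[0,\infty)$ with $\cD(t)\asymp t^p$ as $t\to\infty$;
\item for every nondecreasing $g:[0,\infty)\to(0,\infty)$, a solution on $[0,\infty)$ with $\cD(t)\ge g(t)$ for all large $t$;
\item for every $p>0$, a solution on a bounded interval $[0,t_*)$ with $\cD(t)\asymp(t_*-t)^{-p}$.
\end{enumerate}
\end{Thm}

Since a plane is invariant, the same holds in $\R^d$ for all $d\ge2$. We deduce the theorem from a statement in which the ejection speeds are prescribed by a sequence of angles. Put $m_B=m_3+m_4$ and define $\al\in(0,\pi/2)$ by
$$\cos^2\al=\frac{m_1m_2}{(m_1+m_B)(m_2+m_B)}.$$
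Given $\theta_n\in(0,\pi/2-\al)$, $R_0=1$ and $V_0>0$, set
\begin{equation}\label{EqRV}
R_{n+1}=\frac{\sin(\theta_n+\al)}{\sin\theta_n}R_n,\qquad V_{n+1}=\frac{\cos\theta_n}{\cos(\theta_n+\al)}V_n.
\end{equation}
Both factors are at least $1/\cos\al$.

\begin{Thm}\label{ThmSymb}
Assume \eqref{EqLabel}. Let $\Theta\subset(0,\pi/2-\al)$ be a finite set whose elements are each sufficiently close to an endpoint of this interval and avoid a certain countable set. Both requirements depend only on the masses. If $V_0$ is large, then for every sequence $\theta_n\in\Theta$ there are times $0=t_0<t_1<\cdots$ and a collision-free solution of \eqref{EqN} on $[0,\lim t_n)$ such that
$$t_{n+1}-t_n\asymp R_n/V_n,\qquad \max_{i,k\le4}|Q_i-Q_k|\asymp R_n\ \text{ on }[t_n,t_{n+1}].$$
The positions $Q_5,\dots,Q_N$ and the mass center of $Q_1,\dots,Q_4$ are $O(1+t)$.
\end{Thm}

\subsection{Backgrounds and implications}
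Acceleration by near triple collisions goes back to McGehee \cite{Mc} and Mather--McGehee \cite{MM}. In their collinear model, where double collisions are regularized, Saari and Xia \cite{SX} found super-hyperbolic motions. True noncollision singularities were constructed, for special masses, by Xia \cite{Xi}, Gerver \cite{G}, Xue \cite{X}, and Gerver, Huang and Xue \cite{GHX}.

We take the shuttling binary from \cite{GHX}, where it has equal masses, is perpendicular to the axis, and is accelerated near Lagrange's configuration. The idea of slowing down the return is that of \cite{SX,HX}. In \cite{HX} the messenger is a single body which bounces elastically at one end, and the slow return is obtained by tuning the masses. Here the ejection speed is a free parameter at both ends. The sensitivity of the phase and of the impact parameter after a long flight was exploited in \cite{X,GHX}. We use it in a topological argument, so no derivative estimates are needed for the four-body flow.

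Shadowing homothetic and parabolic homographic orbits at small angular momentum is due to Moeckel \cite{Mo}. The linear theory of Euler's orbits as the eccentricity tends to one was developed in \cite{MSS,HO}. Nondegeneracy conditions along the parabolic orbit appear there as hypotheses. We prove the one that we need by an explicit formula, which we looked for because of Tsygvintsev's monodromy computations in the Lagrange case \cite{T}.

Our results concern forward time only. We also leave the following question open.

{\bf Problem:} \emph{Can $\cD(t)/t$ tend to infinity arbitrarily slowly?}

Section \ref{SPre} sets up the coordinates. Section \ref{SMain} states two propositions, on the local and the global map, and derives the theorems from them. The global map is estimated in Section \ref{SGlobal}. Sections \ref{STriple}--\ref{SLocal} treat the local map and involve only three bodies. Appendix \ref{App} solves two variational equations.

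\section{Preliminaries}\label{SPre}
For $a,b\in\C$ we write $a\cdot b=\Re(\bar ab)$ and $a\wedge b=\Im(\bar ab)$. A \emph{rescaling} multiplies velocities by some $V>0$, lengths by $V^{-2}$ and times by $V^{-3}$. The \emph{mirror image} of a solution $Q(t)$ is the solution $\bar Q(-t)$. It has the same energy and angular momentum.

\subsection{The Jacobi coordinates}
Let $B$ be the mass center of the binary and $Q_0$ that of $Q_1,\dots,Q_4$. Put $z=Q_4-Q_3$, $m_*=m_3m_4/m_B$ and, for $i=1,2$,
$$x_i=\sqrt{\frac{m_im_B}{m_i+m_B}}\,(B-Q_i),\qquad X_i=\sqrt{\frac{m_{3-i}(m_i+m_B)}{m_1+m_2+m_B}}\Big(Q_{3-i}-\frac{m_iQ_i+m_BB}{m_i+m_B}\Big).$$
When $i$ is understood, we call $Q_i$-$Q_3$-$Q_4$ \emph{the triple}, and we write $(x,X)=(x_i,X_i)$ and $(\tilde x,\tilde X)=(x_{3-i},X_{3-i})$. Then
\begin{equation}\label{EqTrans}
\tilde x=x\cos\al-X\sin\al,\qquad \tilde X=-x\sin\al-X\cos\al.
\end{equation}
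The kinetic energy of the four bodies relative to $Q_0$ is $\frac12(|\dot X|^2+|\dot x|^2+m_*|\dot z|^2)$. We denote by $h$ and $J$ the energy and angular momentum of the triple relative to its own mass center.

The Kepler elements of the binary are
$$E=m_*\Big(\frac{|\dot z|^2}2-\frac{m_B}{|z|}\Big),\qquad G=z\wedge\dot z,\qquad A=-\ii G\dot z-m_B\frac z{|z|},$$
and the mean anomaly $\ell$, whose unperturbed frequency is $m_B^{-1}(-2E/m_*)^{3/2}$. If $\ddot z=-m_Bz/|z|^3+F$, then
\begin{equation}\label{EqElements}
\dot E=m_*\dot z\cdot F,\qquad \dot G=z\wedge F,\qquad \dot A=-\ii GF-\ii(z\wedge F)\dot z.
\end{equation}
The deviation of the binary from a collinear motion along its direction of flight is measured by
$$\sigma=\Big(G\sqrt{-E},\ \frac{\dot x\wedge A}{\dot x\cdot A}\Big)\in\R^2,$$
which is invariant under rotations and rescalings.

\subsection{The three-body problem near infinity}
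In auxiliary solutions of the three-body problem we continue $Q_3$-$Q_4$ collisions by the Levi-Civita regularization. The quantities $x,\dot x,z,E,G,A$ are then continuous in time and in the initial condition.

\begin{Lm}\label{LmEscape}
Consider a solution for the triple on $t\ge0$, with $h\le0$, such that $z$ is bounded and $\dot x$ has a nonzero limit. Then for all nearby initial conditions $z$ is uniformly bounded, $|x|\asymp t$ uniformly for large $t$, and $\dot x,E,G,A$ converge uniformly as $t\to\infty$.
\end{Lm}
\begin{proof}
While $E$ stays in a compact subset of $(-\infty,0)$, both $z$ and $|z||\dot z|^2$ are bounded. For large $|x|$ we then have $\ddot x=O(|x|^{-2})$ and $F=O(|z||x|^{-3})$, so the derivatives \eqref{EqElements} are $O(|x|^{-3})$. Along the given solution $E\to h-\frac12|\dot x(\infty)|^2<0$. Start at a late time and integrate these bounds for as long as $\dot x$ and $E$ stay close to their starting values. The changes are small, so this persists forever.
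\end{proof}

\subsection{The blowup coordinates}
Let $e_0\in\R^2$ be the unit vector representing, in the coordinates $q=(x,\sqrt{m_*}z)\in\C^2$, Euler's central configuration with the ordering $Q_1,Q_3,Q_4$ if $i=1$, and $Q_2,Q_4,Q_3$ if $i=2$. Let $e_1\in\R^2$ be a unit vector orthogonal to $e_0$, and write
$$q=re^{\ii\omega}\frac{e_0+\zeta e_1}{\sqrt{1+|\zeta|^2}},\qquad\zeta=\xi+\ii\eta.$$
The potential energy is $-W(\zeta)/r$. When using these coordinates we multiply lengths and times by a common constant, so that $W(0)=1$. Put $dt=r^{3/2}d\tau$, $v=r^{1/2}\dot r$ and $j=Jr^{-1/2}$. With the metric $\|d\zeta\|=|d\zeta|/(1+|\zeta|^2)$ and $'=d/d\tau$, McGehee's equations are
\begin{equation}\label{EqBlowup}
\begin{gathered}
r'=rv,\qquad j'=-\tfrac12vj,\qquad v'=\tfrac12(j^2+\|\zeta'\|^2)+hr,\qquad \omega'=j-\frac{\zeta\wedge\zeta'}{1+|\zeta|^2},\\
\nabla_\tau\zeta'+(\tfrac12v+2\ii j)\zeta'=\operatorname{grad}W,\qquad v^2+j^2+\|\zeta'\|^2=2W+2hr.
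\end{gathered}
\end{equation}
They are invariant under $(\zeta,j,\omega)\mapsto(\bar\zeta,-j,-\omega)$. The solutions with $\zeta\equiv0$ are Euler's homographic orbits.

At a collinear configuration, the Hessian of $W/r$ is $2\mathsf A$ along the line and $-\mathsf A$ across it, where $(\mathsf Ay)_k=\sum_{l\ne k} m_l(y_k-y_l)/|Q_k-Q_l|^3$. At $e_0$ the eigenvectors of $\mathsf A$ are $e_0$ and $e_1$. If $\mu$ is the ratio of the second eigenvalue to the first, then
\begin{equation}\label{EqW}
W=1+\tfrac12(1+2\mu)\xi^2-\tfrac12(\mu-1)\eta^2+O(|\zeta|^3).
\end{equation}
The next lemma is the only place where \eqref{EqLabel} is used.

\begin{Lm}\label{LmMu}
For both triples, $\mu>5/4$.
\end{Lm}
\begin{proof}
Let the masses be $m=m_i,m',m''$ in their order on the line, with consecutive gaps $r_1,r_2$, $r_1+r_2=1$. The central configuration equations give two expressions for the first eigenvalue:
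$$\lambda_0=m+m''+m'(r_1^{-2}+r_2^{-2})=(m+m')r_1^{-3}+m''(1-r_2^{-2})/r_1.$$
Taking the trace of $\mathsf A$ gives the classical formula (cf. \cite{SM})
$$\lambda_0(\mu-1)=m(1+r_1^{-1}+r_1^{-2})+m''(1+r_2^{-1}+r_2^{-2}).$$
We have $m'\le m$. If $r_1\le\frac12$, then $\lambda_0\le m+m''+2mr_1^{-2}$ and so $\mu-1\ge\frac12$. If $r_1>\frac12$, then $\lambda_0\le2mr_1^{-3}<4mr_1^{-2}$ and so $\mu-1>\frac14$.
\end{proof}

\section{The full problem and proof of Theorems \ref{ThmMain} and \ref{ThmSymb}}\label{SMain}

\subsection{The local map}
\begin{Def}
A \emph{scattering orbit} is a collision-free solution for the triple on $\R$, with $h=-\frac12$, such that $z$ is bounded and $\dot x$, $G$ have nonzero limits as $t\to\pm\infty$. Its data are $\theta^\pm\in(0,\pi/2)$, $\Phi$ and $\sigma^\pm$, where
$$\tan\theta^\pm=|\dot x(\pm\infty)|,\qquad\Phi=\arg\big(-\dot x(+\infty)/\dot x(-\infty)\big),\qquad\sigma^\pm=\sigma(\pm\infty).$$
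\end{Def}
Note that $-2E(\pm\infty)=\cos^{-2}\theta^\pm$. The following proposition says that the binary can be sent straight back with almost any incoming and outgoing speeds, and that $\sigma^-$ and $\sigma^+$ can be moved independently along two ellipses. It is proved in Section \ref{SLocal}.

\begin{Prop}\label{PropLocal}
For each of the two triples there is a countable subset of $(0,\pi/2)$ such that, for every finite set $\mathcal A\subset(0,\pi/2)$ disjoint from it, there exist
\begin{itemize}
\item linear isomorphisms $\sM^\pm_\theta$ of $\R^2$, $\theta\in\mathcal A$, and a countable union $\cX$ of lines through $0$;
\item two different lines through $0$ and, for each of them, a sequence of ellipses centered at $0$, of area $\pi$, whose diameters tend to infinity and whose major axes tend to that line,
\end{itemize}
with the following property. Let $\cE$ be one of these ellipses, let $\theta_*^\pm\in\mathcal A$, and let $e^\pm(\cdot)$ be smooth regular arcs in $\sM^\pm_{\theta^\pm_*}\cE$ with $e^\pm(0)\notin\cX$. For every small $\eps>0$ and every $\dt\in(0,\dt_0(\eps))$ there is a continuous family of scattering orbits, indexed by $y\in Y=[-1,1]^5$, such that
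\begin{enumerate}
\item $|\theta^\pm-\theta_*^\pm|$, $|\Phi|$, $|\sigma^-/\dt-e^-(\eps y_4)|$ and $|\sigma^+/\dt-e^+(\eps y_5)|$ are less than $\eps^2$;
\item $\theta^--\theta^-_*$, $\theta^+-\theta^+_*$ and $\Phi$ are nonzero and have the sign of $y_1$, $y_2$ and $y_3$ respectively, whenever that coordinate is $\pm1$;
\item $|A-(-1)^im_Bx/|x||<\eps^2$ at $t=\pm\infty$.
\end{enumerate}
\end{Prop}

We now fix the families used for Theorem \ref{ThmSymb}. Let
$$f(\theta)=-\log\big(\sin\theta\cos^2(\theta+\al)\big),\qquad \tilde f(\theta)=-\log\big(\sin(\theta+\al)\cos^2\theta\big).$$
On $(0,\pi/2-\al)$ the derivative $\tilde f'$ is bounded, whereas $|f'|\to\infty$ at both ends. The requirements on $\Theta$ are that
\begin{equation}\label{Eqf}
|f'|>\max(1,2|\tilde f'|)\quad\text{on }\Theta,
\end{equation}
and that Proposition \ref{PropLocal} apply to $\mathcal A=\Theta\cup(\Theta+\al)$ for both triples.

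The $n$-th encounter involves the triple $i=1$ if $n$ is even and $i=2$ if $n$ is odd. It will have $\theta^-_*=\theta_{n-1}$ and $\theta^+_*=\theta_n+\al$. The incoming data for $n=0$ are any admissible ones. We assign to each encounter one of the two lines of its triple, inductively, so that the lines $l,l'$ of encounters $n,n+1$ satisfy $\sM^+_{\theta_n+\al}l\ne\sM^-_{\theta_n}l'$. This is possible because there are two choices for $l'$.

Attach one ellipse to each of the four lines. For consecutive encounters write $\sM^+_{\theta_n+\al}\cE=\{q_1=1\}$ and $\sM^-_{\theta_n}\cE'=\{q_2=1\}$, with quadratic forms $q_1,q_2$. Only finitely many such pairs occur. If the ellipses are long enough, each quotient $q_2/q_1$ takes values below $\frac14$ and above $4$. For $\varrho\in[\frac12,2]$ the form $q_2-\varrho^2q_1$ is then indefinite, and $\{q_1=1\}$ meets $\{q_2=\varrho^2\}$ on its null lines. The intersections are transverse, since a tangency would make the form degenerate. A given line is null for only one $\varrho$.

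Hence we can multiply the parameter $\dt$ of the second triple by a fixed number in $[1,2]$ so that all these intersections avoid the sets $\cX$ of both triples. Center the arcs $e^\pm$ at such intersections and apply Proposition \ref{PropLocal}. We obtain a family for each $n$, with only finitely many different families in all, whose data satisfy
\begin{equation}\label{EqSigma}
\sigma_n^+(y)-\sigma_{n+1}^-(y')=\dt\eps\big(y_5\mathbf v_n-y_4'\mathbf v_n'+O(\eps)\big)
\end{equation}
for a basis $\mathbf v_n,\mathbf v_n'$ of $\R^2$. We fix $\eps$ small, and then $\dt$.

\subsection{The global map}
If $N>4$, we temporarily modify \eqref{EqN}. For $\max(i,k)\ge5$ we replace $|Q_k-Q_i|^3$ by $\max(|Q_k-Q_i|,D(1+t))^3$, where $D\ge1$ will be chosen last. Then $Q_1,\dots,Q_4$ move in an external field which is $O((1+t)^{-2})$ together with its Lipschitz constant, uniformly in $D$.

Let $\Pi=x\,\overline{\dot x}\,|\dot x|$, which is invariant under rotations and rescalings. For large $\rho$, introduce the section
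$$\mathcal S_n=\{\Re\Pi=-\rho\},$$
formed with the triple of the $n$-th encounter. The five \emph{inner coordinates} on $\mathcal S_n$ are
\begin{equation}\label{EqInner}
\Im\Pi,\qquad\ell,\qquad\arcsin\big(|\dot x|/\sqrt{-2E}\big),\qquad\sigma.
\end{equation}
They determine $(x,\dot x,z,\dot z)$ up to rotation and rescaling, once the sign of $\dot x\cdot A$ is known. That sign will always be determined by Proposition \ref{PropLocal}(3), according to which $A$ points roughly from $Q_2$ to $Q_1$ on every flight. The remaining, \emph{outer} coordinates are $t,X,\dot X,h,\arg\dot x$, and the positions and velocities of $Q_0,Q_5,\dots,Q_N$.

Fix $\mathsf q\in(\frac12,1)$ with $\mathsf q^2>\cos\al$, and put
$$d_n=d_0\mathsf q^n,\qquad\chi_n=R_nV_n^2,\qquad T_n=\frac{R_n\sin\al\cos(\theta_n+\al)}{V_n\sin\theta_n},\qquad T_{-1}=0.$$
Let $\cO_n$ be the set of outer coordinates with
\begin{equation}\label{EqBox}
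\begin{gathered}
\Big|\log\frac{|X||\dot X|^2}{\chi_n}\Big|\le d_n,\qquad\Big|\arg\frac{\dot X}X\Big|\le d_n,\qquad\Big|1+\frac{2h}{|\dot X|^2}\Big|\le d_n^2,\qquad\Big|\arg\frac{-\dot x}X\Big|\le\rho^{-1/2},\\
\max\Big(\big|\log(|\dot X|/V_n)\big|,\ \big|\arg((-1)^nX)\big|\Big)\le\sum_{k<n}\sqrt{d_k},\qquad t\ge\tfrac12T_{n-1}.
\end{gathered}
\end{equation}
In the variables displayed, together with the unrestricted ones, $\cO_n$ is a product of closed intervals. Projecting each variable to its interval gives a retraction onto $\cO_n$.

By Lemma \ref{LmEscape}, every orbit of the $n$-th family crosses $\mathcal S_n$ transversally on its incoming end. Its inner coordinates there are continuous in $y$, and $\Im\Pi$ is bounded independently of $\rho$. Let $\ell^-_n(y)$ be a continuous real lift of its mean anomaly there. A pair $(y,o)\in Y\times\cO_n$ now defines a point of $\mathcal S_n$, with these inner coordinates and with outer coordinates $o$.

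Here and in Section \ref{SGlobal}, $o(1)$ is a quantity that can be made arbitrarily small, uniformly in all other variables including $n$ and $D$, by taking $\rho$ large, then $d_0$ small, then $V_0$ large.

\begin{Prop}\label{PropGlobal}
With this order of choices, the solution starting at $(y,o)\in Y\times\cO_n$ reaches $\mathcal S_{n+1}$ without collisions among $Q_1,\dots,Q_4$. The arrival point, a real lift $\ell$ of its mean anomaly, and the retraction of its outer coordinates to $\cO_{n+1}$ are continuous in $(y,o)$.

For $y'\in Y$, consider the five equations which say that the arrival point has the inner coordinates of the orbit $y'$ of the $(n+1)$-st family. We write the second as $\ell=\ell_{n+1}^-(y')+2\pi K_n$. There is an integer $K_n$ for which the following hold.
\begin{enumerate}
\item The difference of the two sides of the first equation has the sign of $y_3$ when $y_3=\pm1$.
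\item On the closed set of $(y,o,y')$ where the first equation holds, the other four are equivalent to
\begin{equation}\label{EqMatch}
\theta_n^+(y)-\theta_n-\al=\mathsf e_1,\qquad\theta^-_{n+1}(y')-\theta_n=\mathsf e_2,\qquad\sigma_n^+(y)-\sigma^-_{n+1}(y')=\mathsf e_3,
\end{equation}
with continuous functions $\mathsf e_1,\mathsf e_2,\mathsf e_3=o(1)$.
\item If all five equations hold, the outer coordinates at arrival lie in $\cO_{n+1}$. The elapsed time is $(1+o(1))T_n$, and meanwhile $\max_{i,k\le4}|Q_i-Q_k|\asymp R_n$.
\end{enumerate}
\end{Prop}

\subsection{Proof of Theorem \ref{ThmSymb}}
We use the Poincar\'e--Miranda theorem: a continuous map $[-1,1]^k\to\R^k$ has a zero if, for each $l$, its $l$-th component is positive on one of the two faces perpendicular to the $l$-th axis and negative on the other.

{\bf Step 1:} {\it Solving the matching equations.}

Let $o_0\in\cO_0$ be given by $t=0$, $X=1$, $\dot X=V_0$, $h=-V_0^2/2$, $\arg(-\dot x)=0$, $Q_0=\dot Q_0=0$, and $Q_k=\dot Q_k=3\ii kD$ for $k\ge5$. Given $y^0,y^1,\ldots\in Y$, define $o_{n+1}\in\cO_{n+1}$ recursively by retracting the outer coordinates of the arrival point of $(y^n,o_n)$.

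By Tietze's theorem, extend $\mathsf e_1,\mathsf e_2,\mathsf e_3$ continuously to $Y\times\cO_n\times Y$, with the same bounds. At $(y,o,y')=(y^n,o_n,y^{n+1})$ impose the first equation of Proposition \ref{PropGlobal} and the equations \eqref{EqMatch}, the last of them written in the basis $\mathbf v_n,\mathbf v'_n$. Pair these five scalar equations with the variables
$$y^n_3,\quad y^n_2,\quad y^{n+1}_1,\quad y^n_5,\quad y^{n+1}_4.$$
The sign conditions hold by Proposition \ref{PropGlobal}(1), Proposition \ref{PropLocal}(2) and \eqref{EqSigma}, because the finitely many families were fixed before the errors were made small. No variable is paired twice. So, setting the unpaired variables to zero, we can solve any finite number of the equations. By compactness of $Y^{\mathbb N}$, all of them have a common solution.

At this solution the extensions agree with the original functions, and the retractions have no effect by Proposition \ref{PropGlobal}(3). Hence the pieces join to a single solution, which crosses $\mathcal S_n$ at a time $t_n$ and has the stated estimates. This finishes the proof for $N=4$.

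{\bf Step 2:} {\it Removing the modification for $N>4$.}

We confine the four bodies near a double cone, in the spirit of \cite{Q}. We claim that
\begin{equation}\label{EqCone}
|\Im(Q_k-Q_0)|\le|\Re(Q_k-Q_0)|+C(1+t),\qquad k\le4.
\end{equation}
All constants in this step are independent of $D$. We use the description of the flights in Section \ref{SGlobal}. On $[t_n,t_{n+1}]$ the vectors $Q_1-Q_0$ and $Q_2-Q_0$, which are fixed positive multiples of $X_2$ and $X_1$, have length $\asymp R_n$ and make a small angle with the real axis. So \eqref{EqCone} holds for $k=1,2$. It also holds for $k=3,4$ when $B$ is within $cR_n$ of $Q_1$ or $Q_2$, for a small $c>0$.

Let $t$ be any other time in $[t_n,t_{n+1}]$. We have $R_n\le CV_n(1+t_n)$ and $t_{n+1}\le C(1+t_n)$. The angular momentum $X\wedge\dot X+J$ of the four bodies has derivative $O(V_n)$ up to time $t_{n+1}$, so it is $O(V_n(1+t))$. Since $J$ is bounded on the sections, the same bound holds for $X\wedge\dot X$ at time $t_n$ and for $\tilde X\wedge\dot{\tilde X}$ at time $t_{n+1}$.

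On $[t_n,t]$ the body $Q_{3-i}$ is at distance $\asymp R_n$ from the other three, so $X\wedge\ddot X=O(V_n)$ there. Likewise $\tilde X\wedge\ddot{\tilde X}=O(V_n)$ on $[t,t_{n+1}]$. Thus at time $t$ the angular momenta of $Q_1$ and of $Q_2$ about $Q_0$ are $O(V_n(1+t))$. As $G$ is bounded, subtraction gives
$$(B-Q_0)\wedge(\dot B-\dot Q_0)=O(V_n(1+t)).$$
The velocity $\dot B-\dot Q_0$ is a positive combination of $\dot{\tilde x}$ and $\dot X$. It therefore has length $\asymp V_n$ and makes a small angle with the real axis. Since $z$ is bounded, \eqref{EqCone} follows.

The accelerations of $Q_0$ and of $Q_k$, $k\ge5$, are $O(D^{-2}(1+t)^{-2})$. For large $D$ we get $|Q_0|\le t$ and $|Q_k-3\ii kD(1+t)|\le t$. Together with \eqref{EqCone}, this shows for large $D$ that each $Q_k$, $k\ge5$, stays at distance at least $D(1+t)$ from every other body. So our solution solves \eqref{EqN}. \qed

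\subsection{Proof of Theorem \ref{ThmMain}}
Let $a(\theta)$ and $b(\theta)$ be the logarithms of the two factors in \eqref{EqRV}. The quotient $b/a$ tends to $0$ as $\theta\to0$ and to $\infty$ as $\theta\to\pi/2-\al$. Given $\nu>0$, we can therefore take $\Theta=\{\theta',\theta''\}$ in Theorem \ref{ThmSymb} with $b-\nu a$ negative at $\theta'$ and positive at $\theta''$.

Choose $\theta_n=\theta'$ if $V_n\ge V_0R_n^\nu$, and $\theta_n=\theta''$ otherwise. Then $V_n\asymp R_n^\nu$ and $t_{n+1}-t_n\asymp R_n^{1-\nu}$. For $\nu=1-1/p$, summing the geometric progression gives $t_n\asymp R_n^{1/p}$, which is (1). For $\nu=1+1/p$ it gives $t_*-t_n\asymp R_n^{-1/p}$, which is (3).

For (2) take $\nu=1$ and build the sequence from blocks. In the $k$-th block use $\theta''$ exactly $n_k$ times, and then use $\theta'$ until $R_n/V_n\ge R_0/V_0$ again. Each block lasts a time $\asymp1$, so the solution exists for all $t\ge0$. During the $(k+1)$-st block we have $t\le Ck$ and $R_n\ge(\cos\al)^{-n_k}$. It suffices to choose $n_k\ge1$ with $(\cos\al)^{-n_k}\ge k\,g(k^2)$. \qed

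\section{Estimate of the global map}\label{SGlobal}
We prove Proposition \ref{PropGlobal}. Rotate, rescale and shift time so that the solution starts at time $0$ with $|\dot X|=1$ and $X=\chi>0$. Then $|\log(\chi/\chi_n)|\le d_n$, and $\dot X(0)=e^{\ii\gamma}$ with $|\gamma|\le d_n$. Since $\chi_n\ge V_n^2$ and $V_n\ge V_0(\cos\al)^{-n}$, we have
$$\chi^{-1}\log\chi=O(V_n^{-1}),\qquad V_n^{-1}=o(1)\,d_n^2.$$
In the new units, the external field and its Lipschitz constant have time integrals $O(V_n^{-1})$. The field is also $O(\chi^{-1}V_n^{-1})$ pointwise, by the last inequality in \eqref{EqBox}.

{\bf Step 1:} {\it The encounter.}

By Lemma \ref{LmEscape}, there is a time $t'$, depending on $\rho$, with the following property. At time $t'$ after crossing $\mathcal S_n$, every orbit of the family has $|x|\ge2\rho$, and $x/|x|,\dot x,E,G,A$ are within $o(1)$ of their limits at $+\infty$. These orbit segments form a compact collision-free set, and the perturbation by the other bodies tends to zero as $V_0\to\infty$. Using \eqref{EqBox}, our solution has at time $t'$
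$$|x|\ge\rho,\qquad\frac x{|x|}=e^{\ii\Phi(y)}+o(1),\qquad\dot x=e^{\ii\Phi(y)}\tan\theta^+(y)+o(1),\qquad\sigma=\sigma^+(y)+o(1).$$
Moreover $-2E=\cos^{-2}\theta^+(y)+o(1)$. The mean anomaly is close to that of the orbit $y$, so it has a bounded continuous lift at time $t'$. We continue this lift along the flight.

{\bf Step 2:} {\it The flight.}

At time $t'$, formula \eqref{EqTrans} gives $\tilde x=-\chi(\sin\al+o(1))$ and
\begin{equation}\label{EqVel}
\dot{\tilde x}=e^{\ii\Phi(y)}\tan\theta^+(y)\cos\al-\sin\al+o(1).
\end{equation}
As $\eps$ is small, this is close to the positive number $\sin\theta_n/\cos(\theta_n+\al)$. Let $\tilde\Pi$ be the function $\Pi$ of the other triple. Follow the solution for as long as $\Re\tilde\Pi\le-\rho$ and $\dot x,\dot X,E,G,A$ stay within a small fixed distance of their values at $t'$.

On this interval the eccentricity stays in a compact subset of $(0,1)$. With $c>0$ independent of $\rho$, we have
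$$|x|\ge c(\rho+t-t'),\qquad|\tilde x|\ge c\rho,\qquad\Re\dot{\tilde x}\ge c,\qquad|Q_1-Q_2|\ge c\chi.$$
In particular the interval has length $O(\chi)$. Apart from the external field, $\ddot x$ and $\ddot X$ are $O(|x|^{-2}+|\tilde x|^{-2}+\chi^{-2})$. The derivatives \eqref{EqElements}, and the deviation of $\dot\ell$ from the Kepler frequency, are $O(|x|^{-3}+|\tilde x|^{-3})$. All these terms, including the external ones, have integrals $O(\rho^{-1})+O(V_n^{-1})$.

So the interval can end only because $\Re\tilde\Pi=-\rho$. This happens at a time $T\asymp\chi$, and there is no collision before it. At time $T$ we have $|x|\asymp\chi$, and
$$\frac d{dt}\Re\tilde\Pi=|\dot{\tilde x}|^3+O(|\tilde x||\ddot{\tilde x}|)=|\dot{\tilde x}|^3+o(1)>0.$$
Hence the arrival point is continuous in $(y,o)$. The three arguments in \eqref{EqBox} are small at arrival, so the retraction is continuous too.

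Finally, \eqref{EqVel} holds throughout the flight. Therefore
$$\Im\tilde\Pi=|\dot{\tilde x}|\,(\dot{\tilde x}\wedge\tilde x)=\chi|\dot{\tilde x}|\big(\sin\al\cos\al\tan\theta^+(y)\sin\Phi(y)+o(1)\big).$$
Since $\chi$ is large, Proposition \ref{PropLocal}(2) gives assertion (1).

{\bf Step 3:} {\it Flights that hit the target.}

Assume the first equation, so that $\tilde x(T)=O(\rho)$. From now on constants may depend on $\rho$. Write $\dot x(T/2)=e^{\ii\phi}\tan(\theta+\al)$. Then $\theta=\theta^+(y)-\al+o(1)$.

The velocity $\dot X$ varies by $O(V_n^{-1})$ on $[0,T/2]$, and so does $\dot{\tilde X}$ on $[T/2,T]$. Integrate the accelerations twice, starting from $T/2$. The deviation from uniform motion is $O(\log\chi)+O(\chi/V_n)$, so on $[0,T]$
$$X=\chi+te^{\ii\gamma}+O(\chi/V_n),\qquad x=te^{\ii\phi}\tan(\theta+\al)+O(\chi/V_n).$$
Insert this in \eqref{EqTrans}. The imaginary part of $\tilde x(T)=O(\rho)$ gives $\phi=O(d_n)$, and the real part determines $T$. Up to factors $1+O(d_n^2)$, we find
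\begin{equation}\label{EqArrive}
T=\chi\frac{\sin\al\cos(\theta+\al)}{\sin\theta},\qquad|\tilde X(T)|=\chi\frac{\sin(\theta+\al)}{\sin\theta},\qquad|\dot{\tilde X}(T)|=\frac{\cos\theta}{\cos(\theta+\al)}.
\end{equation}
Also $\arg(-\tilde X(T))=O(d_n)$.

The energy of the four bodies relative to $Q_0$ changes by $O(V_n^{-1})$, so $-2E(T/2)=\cos^{-2}(\theta+\al)+O(d_n^2)$. Along the flight $E-E(T/2)=O(|x|^{-2}+|\tilde x|^{-2}+V_n^{-1})$. Integrating $\dot\ell$ gives
$$\ell(T)=c_0\chi e^{f(\theta)}(1+O(d_n^2)),\qquad c_0=m_B^{-1}m_*^{-3/2}\sin\al.$$
Let $K_n$ be the integer part of $c_0\chi_ne^{f(\theta_n)}/2\pi$. Then
\begin{equation}\label{EqPhase}
\log\frac{\ell(T)-\ell^-_{n+1}(y')}{2\pi K_n}=\log\frac\chi{\chi_n}+f(\theta)-f(\theta_n)+O(d_n^2).
\end{equation}
Since $f$ is a diffeomorphism near $\theta_n$, the equation for $\ell$ takes the first form in \eqref{EqMatch}.

At arrival, the third coordinate in \eqref{EqInner} is $\theta^+(y)-\al+o(1)$. Combined with the equation just obtained, this gives the second form in \eqref{EqMatch}. The vectors $\dot{\tilde x}(T)$ and $\dot x(t')$ are parallel up to an angle $o(1)$, so $\sigma=\sigma^+(y)+o(1)$ at arrival. This proves (2).

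{\bf Step 4:} {\it The outer coordinates.}

Assume all five equations. Then \eqref{EqPhase} vanishes, and \eqref{Eqf} gives $\theta-\theta_n=O(d_n)$. By \eqref{EqArrive} and \eqref{Eqf}, at arrival
$$\Big|\log\frac{|\tilde X||\dot{\tilde X}|^2}{\chi_{n+1}}\Big|=|\tilde f(\theta)-\tilde f(\theta_n)|+O(d_n^2)\le\tfrac12d_n+O(d_n^2)\le d_{n+1}.$$
Let $\tilde\gamma=\arg(\dot{\tilde X}/\tilde X)$ and let $\tilde h$ be the energy of the new triple, both at time $T$. Uniform motion preserves $X\wedge\dot X+x\wedge\dot x$, and so does \eqref{EqTrans}. Together with the energy balance this gives
$$|\tilde X||\dot{\tilde X}|\sin\tilde\gamma=\chi\big(\sin\gamma+O(V_n^{-1})\big),\qquad|\dot{\tilde X}|^2+2\tilde h=1+2h(0)+O(V_n^{-1}).$$
The last two trigonometric quotients in \eqref{EqArrive} are at least $1/\cos\al$. Hence
$$|\tilde\gamma|\le(\cos^2\al+o(1))d_n\le d_{n+1},\qquad\big|1+2\tilde h/|\dot{\tilde X}|^2\big|\le(\cos^2\al+o(1))d_n^2\le d_{n+1}^2.$$
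By Step 2, $|\arg(-\dot{\tilde x}/\tilde X)|\le C\rho^{-1}+O(d_n)\le\rho^{-1/2}$, where $C$ is independent of $\rho$. The two quantities under the maximum in \eqref{EqBox} change by $O(d_n)\le\sqrt{d_n}$. Finally, in the original units the elapsed time is $(1+o(1))T_n$ and the size is $\asymp R_n$. This proves (3). \qed

\section{The dynamics near triple collision}\label{STriple}
From now on we consider one triple, in isolation.

\subsection{Passing the Euler fixed point}
Near the fixed point $v=-\sqrt2$, $r=j=\zeta=\zeta'=0$ of \eqref{EqBlowup}, we use $s=-\log r+\mathrm{const}$ as time. We put $\kappa=-2hr$ and eliminate $v$ by the energy relation. By \eqref{EqW}, the linearized equations are
$$2\xi_{ss}-\xi_s=(1+2\mu)\xi,\qquad2\eta_{ss}-\eta_s=-(\mu-1)\eta.$$
The first has exponents $\nu_-<-1$ and $\nu_+>1$. By Lemma \ref{LmMu}, the second has exponents $\Lambda,\bar\Lambda$, where
$$\Lambda=\tfrac14+\ii\beta,\qquad\beta=\tfrac14\sqrt{8\mu-9}>0.$$
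Define $Z=(a,b,c)\in\R\times\R\times\C$ by $\xi=a+b$, $\xi_s=\nu_-a+\nu_+b$, $\eta=\Re c$, $\eta_s=\Re(\Lambda c)$. Then
\begin{equation}\label{EqZ}
Z_s=(\nu_-a,\nu_+b,\Lambda c)+\cN(Z,\kappa,j),\qquad\kappa_s=-\kappa,\qquad j_s=j/2.
\end{equation}
Here $\cN$ is real analytic, has no linear terms, and vanishes for $Z=0$. By the reflection symmetry, its $c$-component is odd in $(c,j)$. So
\begin{equation}\label{EqOdd}
|\cN_c|\le C(|c|+j)(|Z|+\kappa+j).
\end{equation}

Fix a small $\eps_0>0$. For \emph{data} $|a_0|,|b_0|,|c_0|<\eps_0$ and for $0\le\kappa_0\le\eps_0$, consider the following boundary value problems, in the manner of Shilnikov \cite{Sh}:
\begin{itemize}
\item $Z^{\rm s}$ on $[0,\infty)$, with $\kappa=\kappa_0e^{-s}$, $j=0$, $a(0)=a_0$;
\item $Z^{\rm u}$ on $(-\infty,0]$, with $\kappa=0$, $j=\eps_0e^{s/2}$, $(b,c)(0)=(b_0,c_0)$;
\item $Z^L$ on $[0,L]$, with $\kappa=\kappa_0e^{-s}$, $j=\eps_0e^{(s-L)/2}$, $a(0)=a_0$, $(b,c)(L)=(b_0,c_0)$.
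\end{itemize}

\begin{Lm}\label{LmPass}
Each problem has a unique solution with $\sup|Z|\le C_0\eps_0$, where $C_0$ is a constant. It is analytic in the data and continuous in $\kappa_0$ and $L$. Moreover:
\begin{enumerate}
\item $Z^{\rm s}$ is collinear $(c=0)$ and tends to $0$ uniformly. The solutions $\hat c$ of the $c$-equation linearized along $Z^{\rm s}$, with $j=0$, correspond bijectively to their \emph{coefficients} $\lim_{s\to\infty}e^{-\Lambda s}\hat c(s)\in\C$.
\item $Z^{\rm u}(s)=(0,0,e^{\Lambda s}w)+o(e^{s/4})$ as $s\to-\infty$. The \emph{coefficient} $w=w(b_0,c_0)$ satisfies $w(0,0)=0$, and $\partial w/\partial c_0(0,0)$ is invertible.
\item $|c^L(s)|\le Ce^{(s-L)/4}$. If $L\to\infty$ and $e^{\ii\beta L}\to e^{\ii\psi}$, then for fixed $s$
$$Z^L(s)\to Z^{\rm s}(s),\qquad Z^L(L+s)\to Z^{\rm u}(s),\qquad e^{L/4}c^L(s)\to\hat c(s),$$
where $\hat c$ has coefficient $e^{-\ii\psi}w(b_0,c_0)$.
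\end{enumerate}
These limits hold locally uniformly in the data, together with derivatives with respect to the data.
\end{Lm}
\begin{proof}
Write \eqref{EqZ} as an integral equation, integrating $a$ from the left end and $(b,c)$ from the right end. The Lipschitz constant of $\cN$ in $Z$ is $O(\eps_0)$, so we obtain a contraction in the supremum norm, uniformly in $L$. This also works when the four real coordinates of the data are allowed to be complex. The solution is then holomorphic in them, and all bounds below remain valid. By Vitali's theorem it is therefore enough to prove the limits for fixed data.

All exponents have real parts larger than $\frac15$ in modulus. So the same operator contracts in the norm with weight $\mathsf w(s)=e^{-s/5}+e^{(s-L)/5}$, and $|Z^L|\le C\eps_0\mathsf w$. In the same way $|Z^{\rm s}|,|Z^{\rm u}|\le C\eps_0e^{-|s|/5}$. Compactness and uniqueness give the first two limits in (3). Uniqueness and symmetry give $c^{\rm s}=0$. The linearized equation in (1) is an integrable perturbation of $c_s=\Lambda c$, which proves (1).

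Put $\mathsf c(s)=e^{-\Lambda(s-L)}c^L(s)$. By \eqref{EqOdd},
$$|\mathsf c_s|\le C\eps_0\mathsf w(s)\big(|\mathsf c|+\eps_0e^{(s-L)/4}\big).$$
Gronwall's inequality gives $\mathsf c=c_0+O(\eps_0^2)$. It also shows that the variation of $\mathsf c$ on $[s_1,L-s_1]$ is $O(e^{-s_1/5})$. The same argument for $Z^{\rm u}$ shows that $w$ exists and equals $c_0+O(\eps_0^2)$. Cauchy's estimate then gives the invertibility in (2). Along $Z^{\rm u}$ we have $\cN=O(e^{2s/5})$, hence $a,b=O(e^{2s/5})$, which completes (2).

Finally, $e^{L/4}c^L=e^{\Lambda s}e^{-\ii\beta L}\mathsf c$, and $e^{L/4}j\to0$ for fixed $s$. So every subsequential limit of $e^{L/4}c^L$ solves the linearized equation. The bound on the variation of $\mathsf c$ identifies its coefficient as $e^{-\ii\psi}w$.
\end{proof}

\subsection{The collinear three-body problem}
The mirror image of $Z^{\rm s}$ is a collinear orbit ejected from triple collision. We use the following result of McGehee \cite{Mc}. On the regularized collinear collision manifold, which carries the zero energy orbits modulo rescaling, $v$ is a proper function, it increases strictly along nonconstant orbits, and the only fixed points are the two with $v=\pm\sqrt2$.

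\begin{Lm}\label{LmCollinear}
There is a continuous family $\gamma_\lambda$, $0<\lambda<\lambda_1$, of such ejection orbits with $h=-\frac12$, along which $Q_i$ has no further collision, $z$ is bounded, and $|\dot x|\to\tan\theta(\lambda)>0$. The function $\theta(\lambda)$ is continuous and takes every value in $(0,\pi/2)$.
\end{Lm}
\begin{proof}
Take $(a_0,\kappa_0)=((1-\lambda)a_*,\lambda\eps_0)$ for $0\le\lambda\le1$. For now, normalize the ejection orbit so that $t=0$ and $r=1$ at $s=0$. Then $h=-\lambda\eps_0/2$. For $\lambda=0$ we have $b(0)=O(a_*^2)$. So we can choose a small $a_*\ne0$ such that this orbit starts on the side of Euler's shape where the $Q_3$-$Q_4$ collision lies.

Orient the line so that $x>0$. As long as $Q_i$ has no collision, $\ddot x<0$. If it never has one, $\dot x$ decreases to a limit $u(\lambda)\ge0$. Let $\mathcal U$ be the set of $\lambda$ for which $Q_i$ never collides and $u(\lambda)>0$. For $\lambda\in\mathcal U$, the energy relation bounds the smallest mutual distance. The body $Q_i$ cannot remain at a bounded distance from its neighbor, since $\ddot x$ would then be bounded away from zero. So $z$ is bounded. By Lemma \ref{LmEscape}, $\mathcal U$ is open in $[0,1]$ and $u$ is continuous on it.

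We claim that $0\in\mathcal U$. On this orbit $v>\sqrt2$, so $W\ge v^2/2>1$ and the shape never crosses Euler's. Hence the distances from $Q_i$ to the other two bodies are $\asymp r\asymp x$. By McGehee's theorem $v\to\infty$, so $r/t^{2/3}\to\infty$. If $u(0)=0$, then $\ddot x\ge-Cx^{-2}$ would give $\dot x^2\le2C/x$ and $x=O(t^{2/3})$, a contradiction.

The orbit $\lambda=1$ is homothetic and falls back, so $1\notin\mathcal U$. Let $\lambda_1$ be the first point outside $\mathcal U$. By continuity, the orbit $\lambda_1$ satisfies $0\le\dot x\le\dot x(0)$ up to the first collision of $Q_i$. A triple collision needs $x\to0$, and a double collision of $Q_i$ needs $\dot x$ unbounded. So there is no such collision, and $u(\lambda_1)=0$. Since $u(\lambda)\le\dot x(t)$ for every $t$, it follows that $u(\lambda)\to0$ as $\lambda\uparrow\lambda_1$.

After rescaling to $h=-\frac12$ we have $\tan\theta(\lambda)=u(\lambda)/\sqrt{\lambda\eps_0}$. This tends to $\infty$ and to $0$ at the two ends of $(0,\lambda_1)$.
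\end{proof}

The local extreme values of $\theta(\cdot)$ form a countable set. This is the exceptional set of Proposition \ref{PropLocal}. For each $\theta_*\in\mathcal A$ fix $\lambda_*$ with $\theta(\lambda_*)=\theta_*$. Then $\theta(\lambda)-\theta_*$ takes both signs in every neighborhood of $\lambda_*$.

For $h=-\frac12$ we have $\kappa=r$. Fix $r_0\le\eps_0$ so small that, for $\lambda$ near any of the finitely many $\lambda_*$, the initial part $r\le r_0$ of $\gamma_\lambda$ is the mirror image of a solution $Z^{\rm s}$ with $\kappa_0=r_0$ and $a_0=a(\lambda)$, where $|a(\lambda)|<\eps_0/2$. From now on $\kappa_0=r_0$.

\subsection{The two connections}
The parabolic homographic orbit leads from $v=-\sqrt2$ to $v=\sqrt2$. The homothetic orbit with $h=-\frac12$ leads back. We describe the orbits near each of them.

\begin{Lm}\label{LmParabolic}
For small $w\in\C$ there is a locally unique zero energy orbit near the parabolic one, up to rotation and rescaling, that begins with a solution $Z^{\rm u}$ of coefficient $w$ and ends with the mirror image of a solution $Z^{\rm u}$. The equations that determine the data of these two solutions are nondegenerate.

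Let $S(w)$ be the coefficient of the second solution, and let $\Delta(w)$ be the total variation $\omega(+\infty)-\omega(-\infty)$. Then $S$ is analytic, $S(0)=0$, $\det DS\equiv-1$, and
\begin{equation}\label{EqDelta}
\Delta(w)=2\pi-\frac{\sqrt2\beta^2}{\eps_0}\big(|w|^2+|DS(0)w|^2\big)+O(|w|^3).
\end{equation}
\end{Lm}
\begin{proof}
There are six unknown data. The flow from $\{j=\eps_0,v<0\}$ to $\{j=\eps_0,v>0\}$ gives four matching equations, and prescribing $w$ gives two more. A kernel element at the origin would be a nonzero solution of the variational equation that is $o(e^{s/4})$ in the past and bounded in the future. By Lemma \ref{LmPass}(2), the solutions that are $o(e^{s/4})$ in the past form a line. By Lemma \ref{LmA1}, this line is spanned by a solution unbounded in the future. So the implicit function theorem applies.

Let $p=\dot q$ and consider the one-form $\Omega=p\cdot dq-2\,d(q\cdot p)$. Its value on the Hamiltonian vector field is $-2h$, and $d\Omega$ is the symplectic form. Hence, on a family of zero energy orbits, the pullback of $\Omega$ does not depend on which point is chosen on each orbit. In our coordinates,
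$$\Omega=J\Big(d\omega+\frac{\zeta\wedge d\zeta}{1+|\zeta|^2}\Big)+r^{1/2}\big(\langle\zeta',d\zeta\rangle-2\,dv\big).$$
Keep $J$ fixed, choose the point with a fixed value of $s$ on the first solution, and let $s\to-\infty$. Here $r^{1/2}=J\eps_0^{-1}e^{-s/2}$. By Lemma \ref{LmPass}(2), only the terms quadratic in $c$ survive in the last bracket. By the energy relation and $\mu-1=\frac18+2\beta^2$, these terms are
$$\sqrt2\big(\eta_s\,d\eta-(\mu-1)\eta\,d\eta-2\eta_s\,d\eta_s\big)=\sqrt2\beta\big(\tfrac12\,c\wedge dc-\beta\,d|c|^2\big).$$
Thus $\Omega/J=d\omega(-\infty)+\sqrt2\beta\eps_0^{-1}\Omega_0$, where $\Omega_0=\frac12w\wedge dw-\beta\,d|w|^2$. Taking mirror images changes the signs of $\Omega$ and $\omega$. So also $\Omega/J=d\omega(+\infty)-\sqrt2\beta\eps_0^{-1}S^*\Omega_0$, and
$$d\Delta=\sqrt2\beta\eps_0^{-1}(\Omega_0+S^*\Omega_0).$$
Since $d\Omega_0$ is the area form, differentiating gives $\det DS\equiv-1$. The terms $w\wedge dw$ then cancel at leading order. Since $\Delta(0)=2\pi$, we obtain \eqref{EqDelta}.
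\end{proof}

\begin{Lm}\label{LmHomothetic}
Require that the mirror image of a solution $Z^{\rm s}$ be joined to a solution $Z^{\rm s}$ by the flow near the homothetic orbit from $\{r=r_0,v>0\}$ to $\{r=r_0,v<0\}$. The resulting two equations for the two values of $a_0$ have the nondegenerate solution $(0,0)$.

For solutions of the linearized $\eta$-equation along the homothetic orbit, let $T$ be the real linear map that sends the coefficient of the mirror image to the coefficient of the solution itself. Then
$$Tw=\mathsf a\bar w+\mathsf bw,\qquad|\mathsf a|^2-|\mathsf b|^2=1,\qquad\mathsf b\ne0.$$
\end{Lm}
\begin{proof}
A kernel element would give a nonzero solution of $\xi''+\frac12v\xi'=(1+2\mu)\xi$ that tends to zero at both ends. The maximum principle excludes this. The statement on $T$ is proved in Appendix \ref{AppHom}.
\end{proof}

\subsection{The limiting return map}
For $\psi\in\R$ define the area preserving analytic map
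$$F_\psi(w)=T\big(e^{-\ii\psi}S(e^{\ii\psi}w)\big).$$

\begin{Lm}\label{LmElliptic}
There are two different lines and, for each of them, a sequence of values $\psi_0$ with the following properties. For $\psi$ near $\psi_0$, the matrix $DF_\psi(0)$ is conjugate to a rotation by an angle $\varpi(\psi)$, with $\varpi(\psi_0)/\pi$ irrational and $\varpi'(\psi_0)\ne0$. Along the sequence, the invariant ellipses of area $\pi$ have diameters tending to infinity and major axes tending to the line.
\end{Lm}
\begin{proof}
Write $DS(0)w=\mathsf a_1\bar w+\mathsf b_1w$, with $|\mathsf a_1|^2-|\mathsf b_1|^2=1$. Then
$$\tfrac12\operatorname{tr}DF_\psi(0)=\Re\big(\mathsf a\bar{\mathsf a}_1e^{2\ii\psi}\big)+\Re(\mathsf b\mathsf b_1).$$
Since $\mathsf b\ne0$, we have $|\mathsf a\mathsf a_1|>\max(1,|\mathsf b\mathsf b_1|)$. So for a suitable fixed sign, the half trace equals $\pm1$ at two different values of $e^{2\ii\psi}$, with nonzero derivative.

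At these values $DF_\psi(0)\ne\pm\mathrm{Id}$, because $\pm\mathrm{Id}$ are critical points of the trace on $SL_2(\R)$. So each value has exactly one eigenline. The two lines are different, because the eigenvector equation $\mathsf a_1e^{-2\ii\psi}\bar w+\mathsf b_1w=\pm T^{-1}w$ determines $e^{2\ii\psi}$ from $w$.

Let $\psi_0$ approach either value from the elliptic side, through irrational rotation numbers. The invariant form $w\wedge DF_{\psi_0}(0)w$ tends to a form of rank one whose kernel is the eigenline. This gives the assertion on the ellipses.
\end{proof}

These are the lines and ellipses of Proposition \ref{PropLocal}.

\section{Excluding double collisions}\label{SDouble}
The collinear orbits $\gamma_\lambda$ have infinitely many $Q_3$-$Q_4$ collisions. We show that most transverse perturbations remove all of them. Start time at the point where $\gamma_\lambda$ crosses $r=r_0$.

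\begin{Lm}\label{LmDouble}
For $\lambda$ near $\lambda_*$ there are linear isomorphisms $\sM_\lambda$ of $\R^2$, continuous in $\lambda$, and there is a countable union $\cX$ of lines, with the following properties. Consider initial conditions which tend to that of $\gamma_\lambda$, up to rotation, as $\varepsilon\to0$, and which satisfy $(\eta,\eta')=\varepsilon(\mathbf u+o(1))$ and $J=o(\varepsilon)$, with $\mathbf u\neq0$. Then:
\begin{enumerate}
\item $\sigma(+\infty)=\varepsilon(\sM_\lambda\mathbf u+o(1))$, and $\arg x$ varies by $O(\varepsilon)$ on $[0,\infty)$;
\item if $\lambda$ is close to $\lambda_*$ and the direction of $\sM_\lambda\mathbf u$ is close to a given direction outside $\cX$, then for small $\varepsilon$ there is no collision on $[0,\infty)$, and $G(+\infty)\ne0$.
\end{enumerate}
Both statements are locally uniform in $(\lambda,\mathbf u)$.
\end{Lm}
\begin{proof}
Let $\sn=x/|x|$ and $\cV=(G,\sn\wedge A,J)$. From the definitions and \eqref{EqElements},
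$$\dot\sn=\ii\sn\frac{J-m_*G}{|x|^2},\qquad m_B\,\sn\wedge z=-|z|\,(\sn\wedge A+G\,\sn\cdot\dot z),$$
$$\dot G=\mathsf k\,\sn\wedge z,\qquad\sn\wedge\dot A=-G\,\sn\cdot F-\mathsf k\,(\sn\wedge z)(\sn\cdot\dot z),$$
where $\mathsf k=m_i|B-Q_i|(|Q_4-Q_i|^{-3}-|Q_3-Q_i|^{-3})=O(|z||x|^{-3})$. So along every nearby solution, $\cV$ satisfies an exact linear equation $\dot\cV=\mathsf B(t)\cV$. Since $|z||\dot z|^2$ is bounded, $\mathsf B$ is continuous through collisions, also as a function of the initial condition. By Lemma \ref{LmEscape}, $\mathsf B=O((1+t)^{-2})$ uniformly.

Hence the fundamental matrix is invertible for all $t\in[0,\infty]$, and it depends continuously on the initial condition, uniformly in $t$. As $J$ is constant, its upper left $2\times2$ block is invertible as well.

At $t=0$, the first two components of $\cV$ equal $\varepsilon$ times a linear function of $\mathbf u$, up to $o(\varepsilon)$. This linear function is injective. Indeed, if $\cV$ vanishes to first order, then so do $\sn\wedge z$, $z\wedge\dot z$ and $x\wedge\dot x$, so the state is collinear to first order. At $t=\infty$ we have $\sigma=(G\sqrt{-E},\sn\wedge A/\sn\cdot A)$, with $|\sn\cdot A|$ close to $m_B$. This defines $\sM_\lambda$. The equation for $\dot\sn$ gives the rest of (1).

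For (2), note that $G(t)/\varepsilon$ converges uniformly on $[0,\infty]$ to $G_{\lambda,t}(\mathbf u)$, where each $G_{\lambda,t}$ is a nonzero linear form. Let $\mathcal T$ consist of the collision times of $\gamma_{\lambda_*}$ and of $\infty$. It is countable. Put
$$\cX=\bigcup_{t\in\mathcal T}\sM_{\lambda_*}\ker G_{\lambda_*,t}.$$
If $\sM_{\lambda_*}\mathbf u\notin\cX$, then $|G_{\lambda_*,t}(\mathbf u)|$ is bounded below on some interval $[t',\infty]$, and $|z(t)|+|G_{\lambda_*,t}(\mathbf u)|$ is bounded below on $[0,t']$. Both bounds persist under perturbation. So $z$ and $G$ never vanish together, which excludes collisions.
\end{proof}

By taking mirror images, the lemma also applies to incoming ends.

\section{The local map and proof of Proposition \ref{PropLocal}}\label{SLocal}

{\bf Step 1:} {\it Orbits with $P$ revolutions.}

Fix an integer $P\geq 1$, and let $L=(\psi+2\pi m)/\beta$ with a large integer $m$. We look for an orbit with $h=-\frac12$ and $J=\eps_0r_0^{1/2}e^{-L/2}$ which contains $P$ solutions $Z^L$, each followed by the mirror image of a solution $Z^L$. Consecutive pieces are to be joined by the flow, alternately near the parabolic and near the homothetic orbit. There are $8P$ real data and $4(2P-1)$ matching equations.

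We add four more equations. The first piece has $a_0=a(\lambda^-)$ and $e^{-\ii\psi}w(b_0,c_0)=w_1$, and the last piece has $a_0=a(\lambda^+)$. Here $\lambda^\pm$, $w_1$ and $\psi$ are parameters.

Multiply the $c$-components of the matching equations near the homothetic orbit by $e^{L/4}$. These components are odd in $(c,j)$, and $j=O(e^{-L/2})$ there. So by Lemma \ref{LmPass}, as $m\to\infty$ the system converges in $C^1$ with respect to the data, locally uniformly in the parameters.

The limit system is triangular. First, Lemma \ref{LmHomothetic} forces all the intermediate values of $a_0$ to vanish. Then Lemmas \ref{LmParabolic} and \ref{LmHomothetic} determine the remaining data one after another. The $k$-th incoming piece has $e^{-\ii\psi}w(b_0,c_0)=w_k$, where
$$w_{k+1}=F_\psi(w_k),$$
and the last piece has $e^{-\ii\psi}w(b_0,c_0)=T^{-1}w_{P+1}$. This solution is nondegenerate, provided all $w_k$ lie in a fixed small disc. By the implicit function theorem, for large $m$ we obtain true orbits, which depend continuously on the parameters in any compact set where this proviso holds. From the first piece to the last they have no collision, since their shape stays close to Euler's.

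Apply Lemmas \ref{LmEscape} and \ref{LmDouble}, with $\varepsilon=e^{-L/4}$, to the two ends. As $m\to\infty$,
\begin{equation}\label{EqData}
\theta^\pm\to\theta(\lambda^\pm),\qquad e^{L/4}\sigma^-\to\sM^-(\lambda^-)w_1,\qquad e^{L/4}\sigma^+\to\sM^+(\lambda^+)w_{P+1}.
\end{equation}
The isomorphisms $\sM^\pm(\lambda)$ are compositions of those in Lemmas \ref{LmPass}(1) and \ref{LmDouble} and, for $\sM^+$, of $T^{-1}$. They are continuous in $\lambda$ and independent of $P$ and $\psi$. We put $\sM^\pm_{\theta_*}=\sM^\pm(\lambda_*)$, and we let $\cX$ be the union of the sets from Lemma \ref{LmDouble}, for both ends and all $\theta_*\in\mathcal A$.

The rotation accumulated near the homothetic orbit and on the two ends tends to zero. Along $Z^L$ we have $|\omega_s|\le C(j+|c|)\le Ce^{(s-L)/4}$. Dominated convergence therefore gives
\begin{equation}\label{EqPhi}
\Phi\to\sum_{k=1}^P\Delta(e^{\ii\psi}w_k)\pmod{2\pi}.
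\end{equation}

{\bf Step 2:} {\it Accumulating one full turn.}

Let the ellipse $\cE$ belong to the value $\psi_0$ of Lemma \ref{LmElliptic}. Write $\cE=\{\Xi e^{\ii\vartheta}\}$, where the real linear map $\Xi$ conjugates $DF_{\psi_0}(0)$ to the rotation by $\varpi(\psi_0)$. For $\psi$ near $\psi_0$ there are no resonances of order at most four. By the Birkhoff normal form \cite{SM}, $F_\psi$ is conjugate, smoothly in $\psi$, to
$$w\mapsto w\exp\ii\big(\varpi(\psi)+\varpi_1(\psi)|w|^2\big)+O(|w|^4),\qquad\varpi_1(\psi)\in\R.$$
Take $\psi=\psi_0+\varsigma/P$ and $w_1=(c_1I/P)^{1/2}\Xi e^{\ii\vartheta^-}$, where $\varsigma$ is bounded, $I$ is near $1$, and $c_1>0$ is a constant. Each iteration makes a relative error $O(P^{-3/2})$ in the modulus. So for $1\le k\le P+1$,
$$w_k=\Big(\frac{c_1I}P\Big)^{1/2}\big(\Xi e^{\ii\vartheta_k}+O(P^{-1/2})\big),$$
$$\vartheta_k=\vartheta^-+(k-1)\Big(\varpi(\psi_0)+\frac{\varpi'(\psi_0)\varsigma+\varpi_1(\psi_0)c_1I}P\Big).$$
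In particular, Step 1 applies when $P$ is large. Since $\varpi'(\psi_0)\ne0$, we can achieve $\vartheta_{P+1}\equiv\vartheta^+\pmod{2\pi}$ for a prescribed $\vartheta^+$. To do so we take for $\varsigma$ an affine function of $(\vartheta^-,\vartheta^+,I)$, with coefficients bounded uniformly in $P$.

The sums $\sum_ke^{2\ii\vartheta_k}$ are bounded, and the quadratic form in \eqref{EqDelta} is negative definite. So for a suitable $c_1$, independent of $P$,
\begin{equation}\label{EqTurn}
\sum_{k=1}^P\Delta(e^{\ii\psi}w_k)=2\pi P-2\pi I+O(P^{-1/2}).
\end{equation}

{\bf Step 3:} {\it The choice of parameters.}

Put $I=1-\eps^3y_3$. Define $\vartheta^-$ and $\vartheta^+$ continuously by
$$\sM^-_{\theta^-_*}\Xi e^{\ii\vartheta^-}=e^-(\eps y_4),\qquad\sM^+_{\theta^+_*}\Xi e^{\ii\vartheta^+}=e^+(\eps y_5).$$
Let $\lambda^-$ be an affine function of $y_1$ such that $\theta(\lambda^-)-\theta^-_*$ is negative at $y_1=-1$ and positive at $y_1=1$. We take its range so close to the corresponding $\lambda_*$ that $\theta(\cdot)$ and $\sM^-(\cdot)$ differ by less than $\eps^3$ from their values at $\lambda_*$. Define $\lambda^+$ from $y_2$ in the same way.

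Now let $P\ge P_0(\eps)$, and let $m$ be large depending on $P$. By \eqref{EqData}--\eqref{EqTurn}, assertions (1) and (2) of the proposition hold, even with $O(\eps^3)$ in place of $\eps^2$, for the value
$$\dt_{P,m}=(c_1/P)^{1/2}e^{-(\psi_0+2\pi m)/(4\beta)}$$
of $\dt$. Assertion (3) holds because the ends converge to collinear orbits. Since $e^\pm(0)\notin\cX$ and $\eps$ is small, Lemma \ref{LmDouble}(2) shows that all members of the family are scattering orbits.

It remains to reach every small $\dt$. Let $P$ run through the finitely many integers in $[P_0,2e^{\pi/\beta}P_0]$. Then $\log\dt_{P,m}$ crosses an interval longer than $\pi/(2\beta)$, in steps $O(1/P_0)$. Increasing $m$ by one lowers it by $\pi/(2\beta)$. So if $P_0\ge\eps^{-3}$, every sufficiently small $\dt$ equals $(1+O(\eps^3))\dt_{P,m}$ for an admissible pair $(P,m)$. The corresponding family proves Proposition \ref{PropLocal}. \qed

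\appendix
\section{The variational equations}\label{App}
\subsection{Along the parabolic orbit}
Let $\varphi\in(-\frac\pi2,\frac\pi2)$ be half the true anomaly, so that $j^2=2\cos^2\varphi$. Write $\mathrm c=\cos\varphi$, $\mathrm s=\sin\varphi$ and $l=2+4\mu$. By \eqref{EqBlowup} and \eqref{EqW}, the variational equation is
\begin{equation}\label{EqVar}
(\xi_\varphi-4\eta)_\varphi=l\,\mathrm c^{-2}\xi,\qquad(\eta_\varphi+4\xi)_\varphi=(2-2\mu)\,\mathrm c^{-2}\eta.
\end{equation}
As $\varphi\to-\pi/2$, the time $s$ of Section \ref{STriple} satisfies $e^s\asymp\mathrm c^2$.

\begin{Lm}\label{LmA1}
For $\mu>1$, equation \eqref{EqVar} has a solution which is $O(\mathrm c^3)$, together with its $s$-derivative, as $\varphi\to-\pi/2$, and which is unbounded as $\varphi\to\pi/2$.
\end{Lm}
\begin{proof}
Let $u$ solve the scalar equation $u_{\varphi\varphi}=l\,\mathrm c^{-2}u$. Put $l_0=\frac12(3\mu+1)(\mu+2)$ and
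$$\xi=(l\mathrm c^2-l_0)u+\mathrm{sc}\,(2\mu+1-2\mathrm c^2)u_\varphi,\qquad\eta=-l\,\mathrm{sc}\,u+\mathrm c^2(\mu+2-2\mathrm c^2)u_\varphi.$$
One differentiation gives
\begin{align*}
\xi_\varphi-4\eta&=l(2\mu+1)\frac{\mathrm s}{\mathrm c}\,u+(l\mathrm c^2-l_0-2\mu-1)u_\varphi,\\
\eta_\varphi+4\xi&=(2-2\mu)\big((1+\mu)u-\mathrm{sc}\,u_\varphi\big),
\end{align*}
and a second one gives \eqref{EqVar}.

The endpoints are regular singular points of the scalar equation. Near either of them, a nonzero solution is asymptotic to a multiple of $\mathrm c^{-p}$, where $p(p+1)=l$. One root $p$ is greater than $2$ and the other is less than $-3$. For such a solution $\xi/u\to(2\mu+1)p-l_0$. The product of these two possible limits is
$$l_0^2+(2\mu+1)l_0-l(2\mu+1)^2=\tfrac14\mu(\mu-1)(9\mu^2-\mu-2)>0,$$
so neither limit vanishes.

Take the solution $u$ that is positive and $O(\mathrm c^3)$ near $-\pi/2$. By convexity it is increasing on the whole interval. So it cannot tend to zero at $\pi/2$, and therefore it is unbounded there. Hence so is $\xi$.
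\end{proof}

\subsection{Along the homothetic orbit}\label{AppHom}
With $\tau_1=\tau/\sqrt2$ we have $v=-\sqrt2\tanh\tau_1$ and $r=2\cosh^{-2}\tau_1$. The substitution $\eta=u\cosh^{1/2}\tau_1$ turns $\eta''+\frac12v\eta'+(\mu-1)\eta=0$ into the P\"oschl--Teller equation
$$\frac{d^2u}{d\tau_1^2}+\Big(4\beta^2+\frac3{4\cosh^2\tau_1}\Big)u=0.$$
By the definition of $T$, there is a constant $C\in\C\setminus\{0\}$ such that the solution asymptotic to $-\Re(Cwe^{-2\ii\beta\tau_1})$ at $-\infty$ is asymptotic to $\Re(C(Tw)e^{2\ii\beta\tau_1})$ at $+\infty$. The constancy of the Wronskian gives $\det T=-1$, that is, $|\mathsf a|^2-|\mathsf b|^2=1$.

The solution asymptotic to $e^{2\ii\beta\tau_1}$ at $+\infty$ is
$$e^{2\ii\beta\tau_1}\,{}_2F_1\Big(-\frac12,\frac32;\,1-2\ii\beta;\,\frac{1-\tanh\tau_1}2\Big).$$
By Gauss's connection formula, at $-\infty$ it contains $e^{-2\ii\beta\tau_1}$ with the coefficient
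$$\frac{\Gamma(1-2\ii\beta)\,\Gamma(2\ii\beta)}{\Gamma(-\frac12)\,\Gamma(\frac32)}\ne0.$$
Up to sign, this number is the complex linear part of $T^{-1}$. So $T$ is not antilinear, which means that $\mathsf b\ne0$. This completes the proof of Lemma \ref{LmHomothetic}.

\begin{thebibliography}{GHX}
\bibitem[G]{G} J. Gerver, \emph{The existence of pseudocollisions in the plane}, J. Differential Equations 89 (1991).
\bibitem[GHX]{GHX} J. Gerver, G. Huang, J. Xue, \emph{A new mechanism for noncollision singularities}, arXiv:2202.08534.
\bibitem[HO]{HO} X. Hu, Y. Ou, \emph{Collision index and stability of elliptic relative equilibria in planar $n$-body problem}, arXiv:1509.02605.
\bibitem[HX]{HX} G. Huang, J. Xue, \emph{Super-hyperbolic orbits and noncollision singularities in a four-body problem}, arXiv:2302.12410.
\bibitem[MS]{MS} C. Marchal, D. Saari, \emph{On the final evolution of the $n$-body problem}, J. Differential Equations 20 (1976).
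\bibitem[MSS]{MSS} R. Mart\'{\i}nez, A. Sam\`a, C. Sim\'o, \emph{Analysis of the stability of a family of singular-limit linear periodic systems in $\R^4$. Applications}, J. Differential Equations 226 (2006).
\bibitem[MM]{MM} J. Mather, R. McGehee, \emph{Solutions of the collinear four body problem which become unbounded in finite time}, Lecture Notes in Physics 38, Springer, 1975.
\bibitem[Mc]{Mc} R. McGehee, \emph{Triple collision in the collinear three-body problem}, Invent. Math. 27 (1974).
\bibitem[Mo]{Mo} R. Moeckel, \emph{Chaotic dynamics near triple collision}, Arch. Rational Mech. Anal. 107 (1989).
\bibitem[Q]{Q} M. Quaschner, \emph{A general improbability result for non-collision singularities as subsystems with at most four particles}, arXiv:2609.00876.
\bibitem[SX]{SX} D. Saari, Z. Xia, \emph{The existence of oscillatory and superhyperbolic motion in Newtonian systems}, J. Differential Equations 82 (1989).
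\bibitem[Sh]{Sh} L. P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. 3 (1967).
\bibitem[SM]{SM} C. L. Siegel, J. Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.
\bibitem[T]{T} A. Tsygvintsev, \emph{The meromorphic non-integrability of the three-body problem}, J. Reine Angew. Math. 537 (2001).
\bibitem[Xi]{Xi} Z. Xia, \emph{The existence of noncollision singularities in Newtonian systems}, Ann. of Math. 135 (1992).
\bibitem[X]{X} J. Xue, \emph{Non-collision singularities in a planar 4-body problem}, Acta Math. 224 (2020).
\end{thebibliography}
\end{document}
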